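# The rational homotopy type of the discrete cobordism category in dimensions at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h\mathrm{Bord}_d$ be the ordinary category of closed oriented $(d-1)$-manifolds and diffeomorphism classes of cobordisms. Its classifying space was previously known only for $d\le 2$. We determine its rational homotopy type for all $d\ge4$: in every degree at least three, the rational homotopy group has countably infinite dimension. The classes are detected by cospans of fundamental groupoids. We also show that the statement fails for $d=3$.

## 1. Introduction

The category $h\mathrm{Bord}_d$ is the source of Atiyah's topological field theories, and is the homotopy category of the $\infty$-category $\mathrm{Bord}_d$ of smooth oriented cobordisms. It is the motivating example of a *labelled cospan category*. Steinebrunner [St2] introduced these categories in order to compute their classifying spaces. Beardsley–Hackney [BH] and Barkan–Steinebrunner [BS] identified them with properads. This paper addresses the original problem: what is the classifying space $Bh\mathrm{Bord}_d$?

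Throughout, homology and cohomology are rational unless stated otherwise, and classifying spaces of cobordism categories are based at $\varnothing$. The following was known.

* Galatius, Madsen, Tillmann and Weiss [GMTW] proved that $B\mathrm{Bord}_d\simeq\Omega^{\infty-1}MTSO(d)$. Hence
$$\pi_k(B\mathrm{Bord}_d)\otimes\mathbb Q\cong H_{k+d-1}(BSO(d)),\tag{1}$$
which is finite-dimensional. The map $B\mathrm{Bord}_d\to Bh\mathrm{Bord}_d$ is 2-connected, so their theorem determines $\pi_0$ and $\pi_1$ of $Bh\mathrm{Bord}_d$.
* For $d=2$, Tillmann [T] split off a circle, and Juer and Tillmann [JT] conjectured that $Bh\mathrm{Bord}_2\simeq S^1$. Steinebrunner [St2] computed this space and showed that it is rationally a circle.
* Steinebrunner [St1] also computed $Bh\mathrm{Bord}_1$.
* For $d\ge3$, he reduced the rational problem to the positive boundary subcategory, but wrote that he did not expect a meaningful description [St2]. I know of no earlier computation of $\pi_k(Bh\mathrm{Bord}_d)\otimes \mathbb Q$ with $d,k\ge3$.

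**Theorem A.** *For every $d\ge4$,*
$$\pi_k(Bh\mathrm{Bord}_d)\otimes\mathbb Q\;\cong\;\begin{cases}H_d(BSO(d))&k=1,\\ \mathbb Q&k=2,\ d\equiv3 \pmod 4,\\ 0&k=2,\ d\not\equiv 3\pmod 4,\\ \bigoplus_{\mathbb N}\mathbb Q&k\ge3.\end{cases}$$

Since $Bh\mathrm{Bord}_d$ is an infinite loop space, this determines the rational homotopy type of each component. The substance of the theorem is the last line, which follows from a stronger statement.

The labelled cospan structure on $h\mathrm{Bord}_d$ is the functor $\pi_0$ to cospans of finite sets. That target has a rationally contractible classifying space [St2]. We refine $\pi_0$ to the fundamental groupoid. This gives a functor $h\mathrm{Bord}_d\to\mathcal H$, where $\mathcal H$ is the category of finitely presented groupoids and equivalence classes of cospans.

**Theorem B.** *For $d\ge4$ and $k\ge3$, the map $\pi_k(Bh\mathrm{Bord}_d)\otimes\mathbb Q\to H_k(B\mathcal H)$ has infinite rank.*

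So the rational homotopy groups in degrees $\geq 3$ are also infinite-dimensional for every category through which this functor factors. Examples are the unoriented, PL and topological versions of $h\mathrm{Bord}_d$.

The hypothesis $d\ge4$ is sharp.

**Theorem C.** *We have $\pi_2(Bh\mathrm{Bord}_3)\otimes\mathbb Q\cong\mathbb Q$ and $\pi_3(Bh\mathrm{Bord}_3)\otimes\mathbb Q=0$.*

I do not determine the higher groups for $d=3$, nor the torsion.

Section 2 constructs homology classes of $B\mathcal H$ from automorphisms of groups, and Section 3 realizes them by manifolds. Sections 4 and 5 prove that they span infinite-dimensional spaces. Even degrees are handled by explicit cocycles, and odd degrees by Hodge theory and the algebraic $K$-theory of number rings.

## 2. Cospans of groupoids

### 2.1. A transgression

Model an $\infty$-category $\mathcal D$ by a category enriched in Kan complexes, and put
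$$X_p=\coprod_{M_0,\dots,M_p}\ \prod_{i=1}^p\mathrm{Map}(M_{i-1},M_i),\qquad S_p=\pi_0X_p .$$
Then $|X_\bullet|=B\mathcal D$ and $|S_\bullet|=Bh\mathcal D$. Relative groups will refer to mapping cylinders.

Let $C_p$ be the homotopy fibre of the map of rational chain complexes $C_*(X_p)\to C_*(S_p)$, and let $C=\operatorname{hocolim}_p C_p$. Then $H_{k-1}(C)=H_k(Bh\mathcal D,B\mathcal D)$. Since $C_0=0$, the inclusion of the 1-skeleton is a map $C_1[1]\to C$. For $j\ge1$ it induces
$$t\colon H_j(X_1)\longrightarrow H_{j+2}(Bh\mathcal D,B\mathcal D).$$

**Lemma 2.1.**

(a) *The map $t$ is natural in $\mathcal D$. For $z\in H_j(\mathrm{Map}(M,M'))$, the class $t(z)$ lies in the image of the rational relative Hurewicz map based at $M$.*

(b) *Composing $z$ with a fixed morphism does not change $t(z)$. For $j=1$, the map $t$ is onto.*

*Proof.* A component $Y$ of $\mathrm{Map}(M,M')$ gives a map from the unreduced suspension $SY$ to $B\mathcal D$. Its composite to $Bh\mathcal D$ factors through the projection $SY\to[0,1]$. Up to a universal sign, $t$ is the induced map on $H_{j+2}([0,1],SY)=H_j(Y)$. A simply connected suspension is rationally a wedge of spheres, so (a) follows.

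The skeletal spectral sequence of $C$ has $E^1_{pq}=H_q(X_p)$ for $p,q\ge1$, and vanishes otherwise. The map $t$ is its edge map. Thus $t$ kills the image of $d_0-d_1+d_2$, and is onto in the lowest degree. ∎

### 2.2. Contractibility

Let $\mathcal G$ be the $(2,1)$-category of groupoids with finitely many components and finitely presented vertex groups. Its pushouts are the 1-truncations of homotopy pushouts. Let $\mathcal C=\mathrm{Csp}(\mathcal G)$ be the $\infty$-category of cospans in $\mathcal G$, and let $\mathcal H=h\mathcal C$.

Gluing of cobordisms is a homotopy pushout, so the fundamental groupoid defines a functor $\mathrm{Bord}_d\to\mathcal C$ (compare [RS, §4]).

**Proposition 2.2.** *The space $B\mathcal C$ is contractible.*

This is in the spirit of the Raptis–Steimle cospan model of $K$-theory [RS]. We give a direct proof by Steimle's additivity method [Stm].

*Proof.* For $\mathcal D$ with finite colimits, write $\mathbf B(\mathcal D)=B\mathrm{Csp}(\mathcal D)$. This space is connected.

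Consider the source functor $s\colon\mathrm{Csp}(\mathrm{Ar}\,\mathcal D)\to\mathrm{Csp}(\mathcal D)$. The lifts of a cospan $M\to W\leftarrow M'$ with ends $M\to P$ and $M'\to P'$ form the space of objects under $P\cup_MW\cup_{M'}P'$. It follows that the lift
$$(M\to P)\longrightarrow(W\to P\cup_MW)\longleftarrow(M'\to P\cup_MW)$$
is cocartesian. By symmetry, $s$ is also a cartesian fibration. The transport functors therefore have adjoints, and Quillen's Theorem B gives a fibre sequence
$$\mathbf B(\mathcal D_{M/})\to \mathbf B(\mathrm{Ar}\,\mathcal D)\to \mathbf B(\mathcal D)$$
for each $M$. In particular $\mathbf B(\mathcal G)=\mathbf B(\mathcal G_{\varnothing/})\simeq \mathbf B(\mathcal G_{*/})$.

Now take $\mathcal D=\mathcal G_{*/}$, which is pointed. The fibre sequence over $0$ shows that source and cofibre give an equivalence $\mathbf B(\mathrm{Ar}\,\mathcal D)\simeq \mathbf B(\mathcal D)^2$. The pushout-preserving functors $P\mapsto(P\to0)$ and $P\mapsto(P\to P\vee\Sigma P)$ have the same source and cofibre. Taking targets gives $\mathrm{id}+\Sigma=0$ on the homotopy groups of the H-space $\mathbf B(\mathcal D)$.

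A double suspension is simply connected, so $\Sigma^2$ is the zero functor on $\mathcal D$. Hence these homotopy groups vanish. ∎

An action of a group $\Gamma$ on a finitely presented group $\pi$ gives a map $B\Gamma\to\mathrm{Map}_{\mathcal C}(\varnothing,\varnothing)$. By Proposition 2.2, composing with $t$ gives
$$t_\pi\colon H_j(\Gamma)\to H_{j+2}(B\mathcal H).$$

**Theorem 2.3.** *For every $j\ge1$, the images of the maps $t_\pi$ span an infinite-dimensional subspace of $H_{j+2}(B\mathcal H)$.*

This is proved in Sections 4 and 5, using the following groups.

### 2.3. Nilpotent groups

A *skew pair* $(E,I)$ is a finite-dimensional vector space $E$ together with a subspace $I\subset\Lambda^2E$. Restriction defines a bracket $\Lambda^2E^*\to I^*$. Let $N(E,I)$ be the group $E^*\times I^*$ with product
$$(x,u)(x',u')=(x+x',\,u+u'+[x,x']).$$

Suppose that $(E,I)$ is rational and that $\Gamma$ acts on it, preserving a lattice $L\subset E^*$. Then $\Gamma$ acts on the subgroup $\pi=\pi(E,I)=L\times[L,L]$. This group is finitely generated and nilpotent, hence finitely presented. It has two standard properties.

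**(P1)** We have $H^1(\pi)=E$, and $I$ is the kernel of the cup product $\Lambda^2H^1(\pi)\to H^2(\pi)$. This follows from the five-term sequence of the central extension $\pi\to L$.

**(P2)** For a real skew pair $(Q,J)$,
$$\mathrm{Hom}(\pi,N(Q,J))=\{f\colon Q\to E_{\mathbb R}\text{ linear}\mid \Lambda^2f(J)\subset I_{\mathbb R}\}\times\mathrm{Hom}(J,E_{\mathbb R}).$$
Indeed, by Malcev's theorem these homomorphisms are the homomorphisms of the corresponding real Lie algebras. They are determined on the generating space $E_{\mathbb R}^*$, and the displayed condition says that the relations are respected.

## 3. From groups to manifolds

**Proposition 3.1.** *Let $d\ge4$, let $\Gamma$ act on a finitely presented group $\pi$, and let $z\in H_j(\Gamma)$. Then the image of $z$ in $H_j(\mathrm{Map}_{\mathcal C}(\varnothing,\varnothing))$ lifts to $H_j(\mathrm{Map}_{\mathrm{Bord}_d}(\varnothing,\varnothing))$.*

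*Proof.* Consider the tangential structure $\theta\colon B\mathrm{Spin}(4)\times B\pi\to BO(4)$. The group $\Gamma$ acts on it, fixing $B\mathrm{Spin}(4)\times *$. Hence $\Gamma$ acts on the $\theta$-cobordism category $\mathrm{Cob}_\theta$.

Choose morphisms $P_0\to P_1\to\cdots$ with each $P_g=S^3$ and each cobordism equal to $([0,1]\times S^3)\,\#\,(S^2\times S^2)$. Give them spin structures and the constant map to the base point of $B\pi$. These morphisms are fixed by $\Gamma$, and their $\theta$-structures are admissible in the sense of [GRW].

Let $\mathcal N_g\subset\mathrm{Cob}_\theta(\varnothing,P_g)$ consist of the manifolds $W$ whose structure map is 2-connected. This means that $W$ is connected and $\pi_1W\to\pi$ is an isomorphism. The space is nonempty, since $\pi$ is the fundamental group of a closed spin 4-manifold.

Galatius and Randal-Williams [GRW, Theorem 1.5] prove, in all positive even dimensions including four, that the canonical map
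$$\mathcal N:=\operatorname*{hocolim}_g\mathcal N_g\longrightarrow\mathcal P:=\operatorname*{hocolim}_g\ \{\text{paths from $\varnothing$ to $P_g$ in }B\mathrm{Cob}_\theta\}$$
is a homology isomorphism. This map is $\Gamma$-equivariant, so $\mathcal N_{h\Gamma}\to\mathcal P_{h\Gamma}$ is also a homology isomorphism. The disc $D^4$ with its constant map to $B\pi$ gives a fixed point of $\mathcal P$, and hence a section of $\mathcal P_{h\Gamma}\to B\Gamma$. Therefore $z$ lifts to $H_j((\mathcal N_g)_{h\Gamma})$ for some $g$.

The space $(\mathcal N_g)_{h\Gamma}$ carries a bundle of oriented 4-manifolds $W$ with trivialized boundary $S^3$. The maps $W\to B\pi$ identify its family of fundamental groupoids with the family pulled back from $B\Gamma$.

Replace $W$ fibrewise by $W\cup D^4$ if $d=4$, and by
$$\partial(W\times D^{d-3})=(W\times S^{d-4})\cup (S^3\times D^{d-3})$$
if $d\ge5$. By van Kampen's theorem this does not change the family of fundamental groupoids. We obtain the required family of closed $d$-manifolds. ∎

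We now deduce the main theorems from Theorem 2.3. Write $\Pi_k$ for $\pi_k(Bh\mathrm{Bord}_d,B\mathrm{Bord}_d)\otimes\mathbb Q$.

*Proof of Theorem B.* By Lemma 2.1(a), Proposition 3.1 and Theorem 2.3, the map $\Pi_k\to H_k(B\mathcal H,B\mathcal C)=H_k(B\mathcal H)$ has infinite rank. By (1) and the long exact sequence, the image of $\pi_k(Bh\mathrm{Bord}_d)\otimes\mathbb Q$ has finite codimension in $\Pi_k$. ∎

*Proof of Theorems A and C.* The category $h\mathrm{Bord}_d$ is equivalent to a countable category, so its homotopy groups are countable. Together with Theorem B and (1), this proves Theorem A for $k\ne2$.

Now let $d\ge3$, and restrict to the base point components. Their objects are null-bordant. The map $B\mathrm{Bord}_d\to Bh\mathrm{Bord}_d$ is a 2-connected H-map, so $\Pi_3$ equals the relative $H_3$. By Lemma 2.1(b), and by composing with null-bordisms, $\Pi_3$ is spanned by classes $t(f)$ with $f$ an orientation-preserving diffeomorphism of a closed $d$-manifold.

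The boundary of $t(f)$ in
$$\pi_2(B\mathrm{Bord}_d)\otimes\mathbb Q=H_{d+1}(BSO(d))=\Omega^{SO}_{d+1}\otimes\mathbb Q$$
is the class of the mapping torus of $f$. By Neumann [N], an oriented bordism class contains a mapping torus exactly when its signature is zero. The cokernel of this boundary map is $\pi_2(Bh\mathrm{Bord}_d)\otimes\mathbb Q$, which is therefore as stated.

Finally let $d=3$. Twists along embedded spheres and tori generate a subgroup of finite index in the mapping class group of a closed oriented 3-manifold [HM]. Sphere twists have order at most two. Composing $T^2\times[0,1]$ with the mapping cylinder of $-1$ on both boundary tori turns a torus twist into its inverse. So $t$ vanishes on all these twists by Lemma 2.1(b), and $\Pi_3=0$. Also $\pi_3(B\mathrm{Bord}_3)\otimes\mathbb Q=H_5(BSO(3))=0$. Hence $\pi_3(Bh\mathrm{Bord}_3)\otimes\mathbb Q=0$. ∎

## 4. Theorem 2.3 in even degrees

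Let $j=2n\ge2$. We construct explicit $(j+2)$-cocycles on the nerve of $\mathcal H$. They are analogous to state sums in Dijkgraaf–Witten theory, with counting replaced by the Euler characteristic. Their shape also resembles Steinebrunner's cocycles on $h\mathrm{Bord}_1$ [St1].

### 4.1. Euler integration

We use the following standard facts [vdD, Sch]. Semialgebraic maps need not be continuous. The compactly supported Euler characteristic $\chi$ is additive, multiplicative, and invariant under semialgebraic bijections. We have $\chi(\mathbb R^k)=(-1)^k$, so circles and half-open arcs have $\chi=0$.

A *constructible* function is a finite integer combination of indicator functions of semialgebraic sets. It has an integral $\int f\,d\chi$. Integration along the fibres of a semialgebraic map preserves constructibility, and Fubini's theorem holds. We write $[\,\cdot\,]$ for the indicator function of a condition.

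Let $A\subset\mathbb C^\times$ be the unit circle. Fix a real skew pair $(Q,J)$ with an $A$-action such that $Q^A=J^A=0$, and put $N=N(Q,J)$. Its dimension is even, so $\chi(N)=1$. Fix a common multiple $m>0$ of the weights of $Q$ and $J$. A *phase* on a semialgebraic $A$-set is a semialgebraic map $\gamma$ to $A$ with $\gamma(ax)=a^m\gamma(x)$.

For $P\in\mathcal G$, let $H^1(P;N)$ be the set of isomorphism classes of functors $P\to N$. Choose a model of $P$ with finitely many objects, and let $R(P)=\mathrm{Hom}(P,N)$, a real algebraic set. Call a function on $H^1(P;N)$ constructible, or semialgebraic, if its pullback to $R(P)$ is. For constructible $f$, put
$$\int_Pf=\int_{R(P)}f\,d\chi .$$
This is independent of the model, because passing to a skeleton removes a factor $N^k$. The functors isomorphic to the trivial one form a copy of a power of $N$, which has $\chi=1$.

For each $M\in\mathcal G$, choose a phase $\gamma_M$ on the nontrivial classes in $H^1(M;N)$. One can be constructed as follows. A nontrivial class either has nonzero image in $H^1(M;Q^*)$, or comes from a unique nonzero element of $H^1(M;J^*)$. Decompose these representations of $A$ into complex lines. If the first nonzero coordinate is $\zeta$ and has weight $w$, take $(\zeta/|\zeta|)^{m/w}$.

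Let $\delta_M$ be the indicator function of the trivial class on $M$. We suppress pullbacks from the notation.

**Lemma 4.1.**

(a) *If $f$ is $A$-invariant, then $\int_Pf$ is the value of $f$ at the trivial class.*

(b) *Let $W=W'\cup_MW''$, and let $f'$ and $f''$ be constructible on $H^1(W';N)$ and $H^1(W'';N)$. Then*
$$\int_Wf'\delta_Mf''=\int_{W'}f'\delta_M\cdot\int_{W''}\delta_Mf''.$$

(c) *Let $\gamma,\gamma'$ be phases on a semialgebraic $A$-set, and let $f$ be invariant and constructible. Then $\int[\gamma=1]f\,d\chi=\int[\gamma'=1]f\,d\chi$.*

*Proof.* (a) Push the nontrivial locus forward along $\gamma_P$. The result is a constant function on $A$, whose integral is zero.

(b) Choose models in which $M\to W'$ and $M\to W''$ are injective on objects. The strict pushout then models $W$, and $R(W)=R(W')\times_{R(M)}R(W'')$. The pushforwards of $f'$ and $f''$ to $R(M)$ are invariant under $N^{\mathrm{ob}M}$. So they are constant on the orbit of the trivial functor. This orbit has $\chi=1$, and both sides equal the product of the two constants.

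(c) The pushforward of $f$ along $(\gamma,\gamma')$ has the form $(a,a')\mapsto h(a'/a)$. Both sides equal $\int_Ah\,d\chi$. ∎

### 4.2. The cocycle

For $a\in A$, define $\{a\}\in[0,1)$ by $a=\exp(2\pi i\{a\})$. The carrying cocycle $e(a,b)=\{a\}+\{b\}-\{ab\}$ is constructible. Its $n$th cup power, in homogeneous form, is
$$c(a_0,\dots,a_{j})=\prod_{k=1}^ne(b_{2k-1},b_{2k}),\qquad b_k=a_k/a_{k-1}.$$
As a function of either variable, $e$ is zero or the indicator function of a half-open arc. Hence
$$\int_Ac\ d\chi(b_k)=0\quad\text{for each $k$, with the other ratios fixed.}\tag{2}$$

Let $\sigma=(M_0\to\cdots\to M_p)$ be a chain in $\mathcal H$, and let $W$ be the apex of the composite cospan. Write $\delta_i=\delta_{M_i}$ and $\gamma_i=\gamma_{M_i}$. An integrand is understood to be zero wherever a phase appearing in it is undefined. For $p=j+2$, put
$$\Phi(\sigma)=\int_W\delta_0\,\delta_{j+2}\,[\gamma_1=1]\ c(\gamma_1,\dots,\gamma_{j+1}).$$
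This depends only on the equivalence classes of the cospans.

**Proposition 4.2.** *The cochain $\Phi$ is a cocycle.*

*Proof.* Let $\sigma$ have length $j+3$. For $1\le i\le j+2$, the number $\Phi(d_i\sigma)$ is an integral over $W$. Split it as $u_i+v_i$ by inserting $1=(1-\delta_i)+\delta_i$.

Each $u_i$ is an integral over the locus where $\gamma_1,\dots,\gamma_{j+2}$ are all defined. By Lemma 4.1(c), all of them can be computed with the factor $[\gamma_1=1]$. The cocycle identity for $c$ then gives $\sum(-1)^iu_i=0$.

Let $W_1$ be the apex of the first cospan. By Lemma 4.1(b) and (a),
$$v_1=\Big(\int_{W_1}\delta_0\delta_1\Big)\Phi(d_0\sigma)=\Phi(d_0\sigma).$$
Likewise $v_{j+2}=\Phi(d_{j+3}\sigma)$. These terms cancel the two outer faces.

Finally let $1<i<j+2$. Push $\delta_0\delta_i\delta_{j+3}$ forward along the phases $\gamma_k$ with $1\le k\le j+2$ and $k\ne i$. By Lemma 4.1(b), the result is a product
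$$h'(a_1,\dots,a_{i-1})\,h''(a_{i+1},\dots,a_{j+2}).$$
Each factor is invariant under simultaneous rotation of its variables. Set $a_1=1$ and use successive ratios as coordinates. Then $h'h''$ does not depend on the ratio $a_{i+1}/a_{i-1}$. Integrating over this ratio first gives $v_i=0$, by (2). ∎

### 4.3. Evaluation

Let $\Gamma$ act on $\pi$. It then acts on the right on $R=\mathrm{Hom}(\pi,N)$. Let $R^\circ$ be the complement of the trivial homomorphism, with the phase $\gamma$ chosen above. Define
$$\tau(g_0,\dots,g_j)=\int_{R^\circ}[\gamma(xg_0)=1]\ c\big(\gamma(xg_0),\dots,\gamma(xg_j)\big)\,d\chi(x).\tag{3}$$
By Lemma 4.1(c), this is a homogeneous cocycle on $\Gamma$. It is a version of the Becker–Gottlieb transfer.

Its cohomology class is unchanged if $\gamma$ is replaced by any other phase on $R^\circ$. Indeed, the same integral defines a $\Gamma$-invariant cocycle on arbitrary $(j+1)$-tuples of phases, and the usual prism operator compares any two orbit maps.

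**Lemma 4.3.** *For $z\in H_j(\Gamma)$ we have $\Phi(t_\pi z)=\pm\tau(z)$, with a sign depending only on $j$.*

*Proof.* Let $P$ be the one-object groupoid $\pi$. Consider the $\Gamma$-equivariant cospans
$$u_0=(\varnothing\to P\xleftarrow{=}P),\qquad u_1=(\varnothing\to *\leftarrow P),$$
and their reverses $\bar u_0,\bar u_1$. The composite $\bar u_0u_0$ has apex $P$. The other three composites $\bar u_bu_a$ have apex $*$. For $\bar u_1u_1$, this holds because the suspension of $B\pi$ is simply connected.

Let $\mathcal J$ be the pushout of $\infty$-categories $(\{0\}\star B\Gamma)\cup_{B\Gamma}(B\Gamma\star\{1\})$, where $\star$ is the join. Then $\mathrm{Map}_{\mathcal J}(0,1)=B\Gamma$, and $B\mathcal J$ is the suspension of $B\Gamma$. Its homotopy category is $\{0\}\star B\Gamma\star\{1\}$, whose classifying space is contractible. Represent $z$ by a cycle in the nerve of $\Gamma$. In $\mathcal J$, the class $t(z)$ is then represented, up to sign, by the relative cycle $0\star z\star1$, because the boundary of that chain is the suspension of $z$.

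Each pair $(u_a,\bar u_b)$ defines a functor $\mathcal J\to\mathcal C$. It sends $t(z)$ to $t_\pi(z)$ if $a=b=0$. Otherwise it sends $t(z)$ to zero, since the component of $*$ in $\mathrm{Map}_{\mathcal C}(\varnothing,\varnothing)$ is contractible. In the alternating sum of the four relative cycles, the boundaries in $B\mathcal C$ cancel. Thus $\pm t_\pi(z)$ is represented by the absolute cycle
$$\sum_{a,b}(-1)^{a+b}\,(u_a\mid z\mid\bar u_b)$$
in the nerve of $\mathcal H$.

On a chain beginning with $u_1$, the phase $\gamma_1$ is nowhere defined, so $\Phi$ vanishes. The same holds for chains ending with $\bar u_1$, using $\gamma_{j+1}$. On $(u_0\mid z\mid\bar u_0)$, the definition of $\Phi$ is (3). ∎

Suppose now that $\Gamma$ is a discrete subgroup of $G=U(r,r)$, and that $\pi=\pi(E,I)$. Suppose also that the action extends to an algebraic action of $G$ on $(E_{\mathbb R},I_{\mathbb R})$. By (P2), $R$ is an invariant algebraic subset of a representation of $G\times A$. Formula (3) then defines a constructible, hence Borel, integer cocycle on $G$.

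For a Lie group, cohomology with Borel cochains and coefficients in $\mathbb Z$ is naturally isomorphic to the integral cohomology of the classifying space (Wigner [W]; see also [AM]). So $[\tau]$ comes from a class in $H^{2n}(BG)$. This class is determined by its restriction to the diagonal torus $T$.

For $\mu\in\mathrm{Hom}(T,A)\otimes\mathbb Q=H^2(BT)$, let $R^\mu\subset R^\circ$ be the set on which $\exp Y\in T$ acts as $\exp\mu(Y)\in A$, for all $Y\in\mathrm{Lie}(T)$. For an $A$-set $Z$ with a phase, put $\nu(Z)=\chi(\gamma^{-1}(1))$. By Lemma 4.1(c), this does not depend on the phase.

**Lemma 4.4.** *Up to a sign depending only on $n$, we have $[\tau]|_T=m^n\sum_\mu\nu(R^\mu)\,\mu^n$.*

*Proof.* Partition $R^\circ$ into finitely many sets $R_D$ according to the stabilizer $D\subset T\times A$. By semialgebraic choice, there are equivariant semialgebraic bijections $R_D\cong Y_D\times(T\times A)/D$, with trivial action on $Y_D$.

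The character $a\mapsto a^m$ is trivial on $A\cap D$, so it extends to a character $\psi_D$ of $(T\times A)/D$. Use these characters as the phase on $R^\circ$. Then (3) becomes
$$\tau|_T=\sum_D\nu(R_D)\,(\psi_D|_T)^*c,\qquad\nu(R_D)=\chi(Y_D)\chi(\ker\psi_D).$$
The coefficient vanishes unless $(T\times A)/D$ is one-dimensional. That happens exactly when $R_D\subset R^\mu$ for some $\mu$, and then $\psi_D|_T=m\mu$.

Finally, $[c]$ generates $H^{2n}(BA;\mathbb Z)$, since it restricts to a generator on every finite cyclic subgroup. ∎

### 4.4. Infinitely many independent classes

**The cocycles.** Let $Q$ be the real representation of $A$ whose complexification has a basis $e_w$, for $1\le|w|\le4$, where $e_w$ has weight $w$ and $\bar e_w=e_{-w}$. For $\lambda\in\mathbb C^\times$, let $J_\lambda\subset\Lambda^2Q$ have complexification spanned by
$$e_1\wedge e_4-e_2\wedge e_3,\qquad e_1\wedge e_2-e_4\wedge e_{-1},$$
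$$e_2\wedge e_{-1}-e_3\wedge e_{-2},\qquad e_3\wedge e_{-1}-\lambda\, e_4\wedge e_{-2}$$
and their conjugates. These four vectors have weights $5,3,1,2$. So we may take $m=60$, and we obtain cocycles $\Phi_\lambda$ and $\tau_\lambda$.

**The cycles.** Let $V=\mathbb Q(i)^{2r}$ have an orthogonal basis $v_h$ with Hermitian norms $\epsilon_h=\pm1$, of signature $(r,r)$. Let $\Gamma=SU(r,r;\mathbb Z[i])$, and let $y_h$ be the weight of $T$ on $v_h$.

For $w>0$, put $V_w=V^{\otimes w}$ and $V_{-w}=\bar V^{\otimes w}$. Let $E$ and $U$ be the rational forms, fixed by conjugation, of
$$\bigoplus_{1\le|w|\le4}V_w\qquad\text{and}\qquad\bigoplus_{|w|\in\{1,2,3,5\}}V_w.$$

Fix $\kappa\in\mathbb Q(i)^\times$. Define products $V_w\otimes V_{w'}\to V_{w+w'}$ as follows.

* For $(w,w')=(1,4),(2,3),(1,2)$, concatenate tensors.
* For $(w,w')=(4,-1),(2,-1),(3,-2),(4,-2)$, contract the last $|w'|$ factors of $V_w$ against $V_{w'}$ using the Hermitian form.
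* For $(w,w')=(3,-1)$, take $\kappa$ times this contraction.

Extend by conjugation and skew-symmetry, and let all other products be zero. This defines a $G$-equivariant product, given over $\mathbb Q$ by a map $\Lambda^2E\to U$. Let $I_\kappa$ be its kernel, and put $\pi_\kappa=\pi(E,I_\kappa)$.

By (P2), the set $R=\mathrm{Hom}(\pi_\kappa,N(Q,J_\lambda))$ is the product of $\mathrm{Hom}(J_\lambda,E_{\mathbb R})$ with the set of $(x_1,\dots,x_4)\in E_{\mathbb C}^4$ satisfying
$$x_1x_4=x_2x_3,\qquad x_1x_2=x_4\bar x_1,\qquad x_2\bar x_1=x_3\bar x_2,\qquad x_3\bar x_1=\lambda x_4\bar x_2.\tag{4}$$

**Lemma 4.5.** *Let $\kappa=1+pi$ and $\lambda=1+qi$, where $p,q$ are positive integers. For the group $\pi_\kappa$,*
$$([\tau_\lambda]-[\tau_1])|_T=\pm\,2m^{n+1}\,[p=q]\sum_{\epsilon_h=1}y_h^n .$$

*Proof.* We apply Lemma 4.4. Up to equivariant isomorphism, neither the factor $\mathrm{Hom}(J_\lambda,E_{\mathbb R})$ nor the locus where some $x_w$ vanishes depends on $\lambda$. So this locus cancels in the difference, and we may assume that all $x_w$ are nonzero. In each $R^\mu$, the factor $\mathrm{Hom}(J_\lambda,E_{\mathbb R})$ contributes a representation of $A$ without invariants, which has $\chi=1$.

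On $R^\mu$, the vector $x_w$ has $T$-weight $w\mu$, up to a global sign convention. The centre of $G$ acts on $V_w$ with weight $w$. Since both $\mu$ and $4\mu$ occur in $E_{\mathbb C}$, the central weight of $\mu$ is $\pm1$. Thus $\mu=\pm y_h$ for some $h$.

For $\mu=y_h$, write $x_w=s_wv_h^{\otimes w}$ and $\epsilon=\epsilon_h$. Then (4) becomes
$$s_1s_4=s_2s_3,\qquad s_1s_2=\epsilon s_4\bar s_1,\qquad\epsilon s_2\bar s_1=s_3\bar s_2,\qquad\epsilon\kappa s_3\bar s_1=\lambda s_4\bar s_2.$$
Use the phase defined by $s_1$. Its fibre over $1$ consists of $m$ copies of the locus $s_1>0$. On that locus the equations say
$$s_4=\epsilon s_2,\qquad s_3=\epsilon s_1,\qquad s_2\in\mathbb R,\qquad s_2^2=\epsilon(\kappa/\lambda)s_1^2.$$
If $\epsilon\kappa/\lambda$ is a positive real number, this is a pair of open rays, with $\chi=-2$. Otherwise it is empty.

For $\mu=-y_h$, conjugating (4) gives the same answer with $\bar\lambda$ in place of $\lambda$.

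Now $\epsilon\kappa/\lambda>0$ holds exactly when $\epsilon=1$ and $p=q$. The numbers $\epsilon\kappa/\bar\lambda$ and $\epsilon\kappa$ are never positive reals. The formula follows. ∎

The class $\sum_{\epsilon_h=1}y_h^n$ is $n!\,\mathrm{ch}_n$ of the positive subbundle over $BU(r,r)$. On $\Gamma$, it is a nonzero multiple of the image of $\mathrm{ch}_n$ of the tautological bundle under Borel's map
$$H^{2n}(\mathrm{Gr}_r(\mathbb C^{2r});\mathbb R)\to H^{2n}(\Gamma;\mathbb R).$$
For $r$ large, this tautological class is nonzero, and Borel's map is injective [Bo, Theorem 7.5].

Choose $z\in H_{2n}(\Gamma)$ on which the class is nonzero. By Lemmas 4.3 and 4.5, the matrix
$$\Big((\Phi_{1+qi}-\Phi_1)(t_{\pi_{1+pi}}z)\Big)_{p,q\ge1}$$
is diagonal with nonzero diagonal entries. This proves Theorem 2.3 for even $j$. ∎

## 5. Theorem 2.3 in odd degrees

Let $j=2n-1$ with $n\ge1$, and let $X_\bullet$ be the simplicial space of §2.1 for $\mathcal C$. We construct a characteristic class that is additive under composition. A weight argument then shows that its secondary class factors through $t$.

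### 5.1. An additive characteristic class

Fix a complex skew pair $(Q,J)$. For a complex skew pair $(E,I)$, let
$$Z(E)=\{f\colon Q\to E\text{ linear and injective}\mid(\Lambda^2f)^{-1}(I)=J\}/\mathbb C^\times .$$
This is a locally closed subvariety of $\mathbb P\,\mathrm{Hom}(Q,E)$. Put $\alpha(E)=\chi(Z(E))$.

Suppose an algebraic torus $T$ acts on $(E,I)$. Regard each weight space $E_\mu$ as a skew pair using $I\cap\Lambda^2E_\mu$. Then $Z(E)^T=\coprod_\mu Z(E_\mu)$, so
$$\alpha(E)=\sum_\mu\alpha(E_\mu).\tag{5}$$

Suppose next that a linear algebraic group $G$ acts on $(E,I)$, and let $T$ be a maximal torus. The polynomial $\sum_\mu\alpha(E_\mu)\mu^n$ is invariant under the normalizer of $T$. It therefore defines a class
$$\xi(E)\in H^{2n}(BG).$$
By (5), the same formula describes the restriction of $\xi(E)$ to every subtorus. Hence $\xi(E)$ is natural for homomorphisms of algebraic groups.

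A cospan with apex $W$ has a skew pair, consisting of $H^1(W;\mathbb C)$ and the kernel of its cup product. To apply $\xi$ to it, we pass to Zariski closures.

Let $\mathcal L$ be the finite-dimensional local system $H^1(W;\mathbb C)\oplus H^2(W;\mathbb C)$ on $X_1$. For $0\le a\le b\le p$, let $\mathcal L_{ab}$ be its pullback along the corresponding simplicial operator $X_p\to X_1$. Define a groupoid $Y_p$ whose objects are the vertices of $X_p$. Its variety of morphisms $x\to x'$ is the Zariski closure of the set of parallel transports in
$$\prod_{a\le b}\mathrm{Iso}(\mathcal L_{ab}(x),\mathcal L_{ab}(x')).$$
Simplicial operators act by reindexing the factors. Thus $Y_\bullet$ is a simplicial algebraic groupoid with discrete sets of objects, and the isomorphism classes in $Y_p$ form the set $S_p$. Write $BY_p$ for its nerve, a simplicial object in disjoint unions of smooth varieties. There are natural maps
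$$X_p\to BY_p\to S_p.$$

The automorphism groups in $Y_1$ preserve cup products, so the classes $\xi(H^1(W;\mathbb C))$ define $\xi\in H^{2n}(BY_1)$.

**Lemma 5.1.** *On $BY_2$ we have $d_1^*\xi=d_0^*\xi+d_2^*\xi$.*

*Proof.* Use complex coefficients, and consider an object of $Y_2$ with composite $W=W'\cup_MW''$. The map from a space to its 1-truncation is an isomorphism on $H^1$ and injective on $H^2$. Moreover, $\pi_1X_2$ acts trivially on $H^*(M)$.

By Mayer–Vietoris, $\pi_1X_2$ therefore acts trivially on the kernel and cokernel of $H^1(W)\to H^1(W')\oplus H^1(W'')$. It also acts trivially on the kernel of the corresponding map on $H^2$. These properties pass to the Zariski closure.

So, for a torus in that closure and a weight $\mu\ne0$,
$$H^1(W)_\mu\cong H^1(W')_\mu\oplus H^1(W'')_\mu,\qquad H^2(W)_{2\mu}\hookrightarrow H^2(W')\oplus H^2(W'').$$
The kernel of the cup product on $H^1(W)_\mu$ is thus the sum of the two individual kernels and $H^1(W')_\mu\otimes H^1(W'')_\mu$. It is preserved by scaling the first summand. Applying (5) to this scaling gives
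$$\alpha(H^1(W)_\mu)=\alpha(H^1(W')_\mu)+\alpha(H^1(W'')_\mu).$$
Multiply by $\mu^n$ and sum over $\mu$. The weight zero contributes nothing. ∎

### 5.2. The secondary class factors through $t$

We work in the ind-completion of the category of real mixed Hodge structures, and use the following standard results.

**(H1)** Real singular chains lift to a functor $\mathsf C$ from smooth complex varieties to the derived $\infty$-category of this category ([Be], [CH, §§5–6]). We extend $\mathsf C$ to disjoint unions and simplicial objects by colimits. On a simplicial set it is $C_*(-)\otimes\mathbb R(0)$.

**(H2)** We have $\mathrm{Ext}^i(\mathbb R(0),-)=0$ for $i\ge2$, and $\mathrm{Ext}^1(\mathbb R(0),\mathbb R(n))=\mathbb C/(2\pi i)^n\mathbb R\cong\mathbb R$ [Be]. So, if all homology of a complex $D$ has negative weights, then naturally
$$\mathrm{Hom}(\mathbb R(0)[k],D)=\mathrm{Ext}^1(\mathbb R(0),H_{k+1}D).$$

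**(H3)** For a linear algebraic group $G$, the odd homology of $BG$ vanishes, and $H_{2q}(BG;\mathbb R)$ is a sum of copies of $\mathbb R(q)$, which has weight $-2q$ [De, §9.1].

Let $D_p$ be the fibre of $\mathsf C(BY_p)\to\mathsf C(S_p)$, and put $D=\operatorname{hocolim}_pD_p$. There are compatible maps $C_p\otimes\mathbb R(0)\to D_p$. Hence a class $z\in H_{2n-1}(X_1)$ gives a map $\mathbb R(0)[2n-1]\to D_1$. By (H2) and (H3), this is an element
$$\rho(z)\in\mathrm{Ext}^1(\mathbb R(0),H_{2n}D_1).$$
Regard $(2\pi i)^n\xi$ as a morphism $H_{2n}D_1\to\mathbb R(n)$. Let $\beta(z)\in\mathbb R$ be the image of $\rho(z)$ under this morphism.

**Proposition 5.2.** *If $t(z)=0$, then $\beta(z)=0$.*

*Proof.* Consider the spectral sequence $E^1_{pq}=H_qD_p\Rightarrow H_{p+q}D$. Its terms vanish unless $p\ge1$ and $q$ is positive and even. Row $q$ is pure of weight $-q$. The spectral sequence therefore degenerates at $E^2$, and all weights in $H_*D$ are negative.

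Since the column $p=0$ vanishes, $E^2_{1,2n}$ is a subobject of $H_{2n+1}D$. The quotient has negative weights, so it receives no nonzero map from $\mathbb R(0)$. Thus
$$\mathrm{Ext}^1(\mathbb R(0),E^2_{1,2n})\longrightarrow\mathrm{Ext}^1(\mathbb R(0),H_{2n+1}D)\tag{6}$$
is injective.

The composite $\mathbb R(0)[2n]\to D_1[1]\to D$ factors through the map $\mathbb R(0)[2n]\to C\otimes\mathbb R(0)$ given by $t(z)$. If $t(z)=0$, it is zero. By (H2) and the injectivity of (6), the image of $\rho(z)$ in $\mathrm{Ext}^1(\mathbb R(0),E^2_{1,2n})$ then vanishes. By Lemma 5.1, $\xi$ factors through $E^2_{1,2n}$. Hence $\beta(z)=0$. ∎

### 5.3. Number fields

Let $F$ be a number field, and let $\sigma$ range over its embeddings in $\mathbb C$.

**Lemma 5.3.** *There is a 3-dimensional subspace $J\subset\Lambda^2F^7$ whose conjugates $J_\sigma\subset\Lambda^2\mathbb C^7$ lie in distinct $PGL_7(\mathbb C)$-orbits and have stabilizers with nonzero Euler characteristic.*

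*Proof.* The Grassmannian $\mathrm{Gr}$ of 3-planes in $\Lambda^2\mathbb C^7$ has dimension $54$.

An involution in $PGL_7(\mathbb C)$ lifts to a diagonalizable matrix with eigenvalues $\pm1$, of multiplicities $a$ and $7-a$. Put $s=a(7-a)\in\{6,10,12\}$. The conjugacy class has dimension $2s$, and the eigenspaces on $\Lambda^2\mathbb C^7$ have dimensions $s$ and $21-s$. The fixed components in $\mathrm{Gr}$ thus have dimensions
$$k(s-k)+(3-k)(18-s+k),\qquad 0\le k\le3.$$
Adding $2s$ gives $54-s$, $37+s$, $16+3s$ and $5s-9$. All of these are less than $54$.

So, on a dense open subset of $\mathrm{Gr}$, stabilizers contain no involution and hence no nontrivial torus. Such a stabilizer has unipotent identity component, so its Euler characteristic is positive.

Orbits have dimension at most $48$. The required conditions therefore hold on a dense open subset of $\prod_\sigma\mathrm{Gr}$. Finally, $\mathrm{Gr}(F)$ is Zariski dense in this product, because $F^{54}$ is a rational form of $\prod_\sigma\mathbb C^{54}$. ∎

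Regard $E=F^7\otimes_FF^r$ as a rational vector space. Let $I$ be the kernel of
$$\Lambda^2_{\mathbb Q}E\to(\Lambda_F^2F^7/J)\otimes_F\mathrm{Sym}^2_FF^r,\qquad(x\otimes v)\wedge(x'\otimes v')\mapsto(x\wedge x')\otimes vv'.$$
The group $\Gamma=GL_r(\mathcal O_F)$ acts on $\pi=\pi(E,I)$.

By Borel [Bo], $K_j(\mathcal O_F)\otimes\mathbb Q\subset H_j(GL_\infty(\mathcal O_F))$ is finite-dimensional. For $r$ large, we lift it to a subspace of $H_j(\Gamma)$.

**Proposition 5.4.** *The map $t_\pi\colon K_j(\mathcal O_F)\otimes\mathbb Q\to H_{j+2}(B\mathcal H)$ is injective.*

*Proof.* By (P1), the skew pair of $\pi$ is $(E_{\mathbb C},I_{\mathbb C})$. The action of $\Gamma$ on it extends to $G=\prod_\sigma GL_r(\mathbb C)$. The weights of the diagonal torus are its coordinates $y_{\sigma,h}$, and the corresponding weight spaces are the skew pairs $(\mathbb C^7,J_\sigma)$.

Fix $\sigma$ and take $(\mathbb C^7,J_\sigma)$ as the reference pair in §5.1. By Lemma 5.3, the invariant $\alpha$ takes a nonzero value $\alpha_\sigma$ on this pair and vanishes on its other conjugates. Thus
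$$\xi(E_{\mathbb C})=\alpha_\sigma\sum_hy_{\sigma,h}^n,$$
which is $\alpha_\sigma n!\,\mathrm{ch}_n$ of the $\sigma$th factor of $G$.

The construction of $\beta$ is natural in the algebraic group. We may therefore compute it using $G$, by comparing through the Zariski closure of $\Gamma$ in $G\times\mathrm{Aut}_{Y_1}(\pi)$. For the class $\mathrm{ch}_n$ of $GL_r(\mathbb C)$, this construction is the Beilinson regulator. So $\beta(z)$ is a nonzero multiple of the Beilinson regulator of $\sigma_*z$.

For $n=1$, this regulator is $\log|\det|$. For $n\ge2$, it is a nonzero multiple of the Borel regulator [Bu]. By the theorems of Dirichlet and Borel [Bo], the regulators at all embeddings are jointly injective on $K_j(\mathcal O_F)\otimes\mathbb Q$. Now apply Proposition 5.2. ∎

By the same theorems, $K_j(\mathcal O_F)$ has rank at least $r_2-1$ for odd $j$, where $r_2$ is the number of complex places of $F$. This is unbounded as $F$ varies. This proves Theorem 2.3 for odd $j$, and completes the proofs of Theorems A and B. ∎

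## References

[AM] T. Austin and C. C. Moore, *Continuity properties of measurable group cohomology*, Math. Ann. 356 (2013).

[BS] S. Barkan and J. Steinebrunner, *The equifibered approach to ∞-properads*, arXiv:2211.02576.

[BH] J. Beardsley and P. Hackney, *Labelled cospan categories and properads*, arXiv:2206.00698.

[Be] A. Beilinson, *Notes on absolute Hodge cohomology*, Contemp. Math. 55 (1986).

[Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. Éc. Norm. Supér. 7 (1974).

[Bu] J. I. Burgos Gil, *The Regulators of Beilinson and Borel*, CRM Monograph Series 15, 2002.

[CH] J. Cirici and G. Horel, *Mixed Hodge structures and formality of symmetric monoidal functors*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

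[GMTW] S. Galatius, I. Madsen, U. Tillmann and M. Weiss, *The homotopy type of the cobordism category*, Acta Math. 202 (2009).

[GRW] S. Galatius and O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds. II*, Ann. of Math. 186 (2017).

[HM] S. Hong and D. McCullough, *Mapping class groups of 3-manifolds, then and now*, Contemp. Math. 597 (2013).

[JT] R. Juer and U. Tillmann, *Localisations of cobordism categories and invertible TFTs in dimension two*, Homology Homotopy Appl. 15 (2013).

[N] W. D. Neumann, *Fibering over the circle within a bordism class*, Math. Ann. 192 (1971).

[RS] G. Raptis and W. Steimle, *A cobordism model for Waldhausen K-theory*, J. London Math. Soc. 99 (2019).

[Sch] P. Schapira, *Operations on constructible functions*, J. Pure Appl. Algebra 72 (1991).

[Stm] W. Steimle, *An additivity theorem for cobordism categories*, Algebr. Geom. Topol. 21 (2021).

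[St1] J. Steinebrunner, *The classifying space of the one-dimensional bordism category and a cobordism model for TC of spaces*, arXiv:2004.14902.

[St2] J. Steinebrunner, *The surface category and tropical curves*, arXiv:2111.14757.

[T] U. Tillmann, *The classifying space of the 1+1 dimensional cobordism category*, J. reine angew. Math. 479 (1996).

[W] D. Wigner, *Algebraic cohomology of topological groups*, Trans. Amer. Math. Soc. 178 (1973).
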